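\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\aut}{\mathfrak{aut}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}

\begin{document}

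\title{Complexification of Group Actions on Coverings of Quasi-Projective
Manifolds\\(The Nadel--Frankel Theorem without Curvature)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study real Lie groups of biholomorphisms of a quasi-projective manifold $Y$
and of its Galois coverings. We assume nothing about curvature, Kodaira
dimension or pseudoconvexity. We first prove that a holomorphic vector field on
$Y$ which is complete in real time is complete in complex time. More generally,
let a connected Lie group $G$ act on a Galois covering $X$ of $Y$ and be
normalized by the deck group $\Gamma$. We prove that the elements of its Lie
algebra which are complete in complex time form an ideal, and that the quotient
is semisimple without compact factors. These results hold for Zariski open
subsets of compact K\"{a}hler manifolds. We then identify the quotient when $Y$
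is quasi-projective, $X$ is the universal covering and $\Gamma\cap G$ is a
lattice in $G$. It is the Lie algebra of the automorphism group of a bounded
symmetric domain $D$, the manifold $X$ is biholomorphic to a product
$D\times F$, and a complex flow exists on $X$ exactly as long as it exists on
$D$. This extends the theorems of Nadel and Frankel on manifolds with ample
canonical bundle to every Kodaira dimension. Examples show the role of the
hypotheses.
\end{abstract}

\tableofcontents

\section{Introduction}

We call a holomorphic vector field $v$ on a complex manifold \emph{complete} if
the solutions of $\dot{x}=v(x)$ exist for all real times. We call it
\emph{$\C$-complete} if both $v$ and $iv$ are complete. A complete field
generates an action of $\R$ by biholomorphisms, and this action extends to $\C$
exactly when the field is $\C$-complete.

In dimension one the difference between the two notions is well understood. On
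an algebraic curve, compact or not, every complete field is $\C$-complete. On
the universal covering of an algebraic curve this fails only for the unit disk.
There the complete fields form the simple Lie algebra $\mathfrak{sl}_{2}(\R)$,
and no non-zero one is $\C$-complete.

In higher dimensions all vector fields on a compact manifold are $\C$-complete,
and the automorphism group is a complex Lie group by the theorem of Bochner and
Montgomery \cite{BM}. Forstneri\v{c} proved that complete fields are
$\C$-complete on Stein manifolds without non-constant negative plurisubharmonic
functions, in particular on affine manifolds. See \cite{Fo}. Ahern, Flores and
Rosay \cite{AFR} replaced the Stein property by the existence of a
plurisubharmonic exhaustion. A quasi-projective manifold need not have such an
exhaustion, and the hypothesis on negative plurisubharmonic functions is not
sufficient by itself. See Appendix II.

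Coverings have been studied mainly under negativity assumptions, in connection
with Kazhdan's conjecture on bounded domains with compact quotients. Let $X$ be
the universal covering of a compact manifold with ample canonical bundle. Nadel
proved in \cite{Na} that $\Aut^{0}(X)$ is semisimple without compact factors.
Frankel proved in \cite{Fr} that $X$ is the product of a bounded symmetric
domain and a manifold with discrete automorphism group. Farb and Weinberger
developed a Riemannian theory for closed aspherical manifolds. See \cite{FW}.
Recently Kuai, Liu and Wu \cite{KLW} proved the splitting for contractible
bounded domains which have the uniform squeezing property and a quotient of
finite volume. In another direction, Griffiths, Robles and Toledo \cite{GRT}
showed that quotients of non-classical flag domains are not algebraic.

The proofs in \cite{Na}, \cite{Fr} and \cite{KLW} start from a
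K\"{a}hler-Einstein metric of negative Ricci curvature. Without negativity the
groups are no longer semisimple. For example
$\mathrm{SL}_{2}(\R)\ltimes\R^{2}$ acts on the universal covering of the
universal elliptic curve. The problem is then to decide, for an arbitrary
quasi-projective manifold, which symmetries of a covering fail to complexify
and what the obstruction is. In this paper we will show that the picture in
dimension one is the general one. For the finest statement we need the
following condition on a connected Lie group $G$ acting on a covering with deck
group $\Gamma$:

\begin{condition}
\label{Lat}The group $\Gamma\cap G$ is a lattice in $G$.
\end{condition}

Condition \ref{Lat} holds automatically for the identity component of the group
of holomorphic isometries of the lift of any Hermitian metric of finite volume.
See Appendix I. Our main result is the following Theorem:

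\begin{theorem}
\label{Main}Let $Y$ be a connected Zariski open subset of a compact K\"{a}hler
manifold, and let $X\rightarrow Y$ be a connected unramified Galois covering
with group $\Gamma$. Let $\fg$ be a finite dimensional real Lie algebra of
complete holomorphic vector fields on $X$ which is invariant under $\Gamma$,
and let $G$ be the connected Lie group of biholomorphisms that it generates.

\textbf{A.} The $\C$-complete elements of $\fg$ form an ideal $\fn$, and
$\fg/\fn$ is zero or semisimple without compact factors. In particular every
complete holomorphic vector field on $Y$ is $\C$-complete.

\textbf{B.} Suppose that $Y$ is quasi-projective, that $X$ is its universal
covering and that Condition \ref{Lat} holds. Then $X$ is biholomorphic to
$D\times F$, where $D$ is a bounded symmetric domain, possibly a point. The
projection to $D$ is equivariant under $G$ and $\Gamma$, and it identifies
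$\fg/\fn$ with the Lie algebra $\aut(D)$ of $\Aut(D)$. A trajectory of an
element of $\fg+i\fg$ exists in $X$ exactly as long as the corresponding
trajectory exists in $D$.
\end{theorem}

Parts \textbf{A} and \textbf{B} are proved in Theorems \ref{Semi} and
\ref{Split}. The vector fields are not assumed to be algebraic, and the action
is not assumed to be proper. We do not know whether the product decomposition
holds without Condition \ref{Lat}.

As in \cite{Fo}, we study the time for which a trajectory exists in the
imaginary direction. We replace the Stein property by the extension of
meromorphic maps into the compactification of $Y$. For an abelian algebra the
admissible imaginary times form a convex body, and we apply the Brunn-Minkowski
inequality to it. This step is close to Berndtsson's complex form of
Pr\'{e}kopa's theorem \cite{Be}. For part \textbf{B} we follow Frankel's plan
of showing that a $\Gamma$-equivariant harmonic map is $G$-equivariant. No
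invariant K\"{a}hler metric is available, so we work with period maps and
control them by the Schwarz Lemma.

\section{Flows in Imaginary Time}

\subsection{Basic Definitions}

We keep the notation of Theorem \ref{Main}. We write
$Y=\overline{Y}\setminus Z$, where $(\overline{Y},\omega)$ is a compact
K\"{a}hler manifold of dimension $n$ and $Z$ is a proper analytic subset. The
covering map is $p:X\rightarrow Y$, and $\Delta$ is the unit disk. We identify
the Lie algebra of a Lie group with its right invariant vector fields. We will
use the following Theorem of Palais. See \cite{Pa}, Chapter IV.

\begin{theorem}
\label{Palais}If a finite dimensional real Lie algebra of vector fields is
spanned by complete fields, then all its elements are complete, and it
integrates to an action of the corresponding simply connected Lie group.
\end{theorem}

\begin{lemma}
\label{ideal}The set $\fn$ of $\C$-complete elements of $\fg$ is a
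$\Gamma$-invariant ideal.
\end{lemma}

\textbf{Proof: }The set $\fn$ is invariant under $G$ and $\Gamma$, so its span
$\fn^{\prime}$ is an ideal. The Lie algebra $\fn^{\prime}+i\fn^{\prime}$ is
spanned by complete fields. Theorem \ref{Palais} gives $\fn^{\prime}=\fn$.
$\blacksquare$

\begin{definition}
For $x\in X$ and $v\in\fg$, the exit time $t(x,v)\in(0,\infty]$ is the supremum
of those $T$ for which the trajectory $x_{s}$ of $iv$ with $x_{0}=x$ exists for
$0\leq s\leq T$.
\end{definition}

The function $t$ is lower semicontinuous on $X\times\fg$. For $\lambda>0$ and
for $g$ in $G$ or in $\Gamma$ we have
\begin{equation}
t(x,\lambda v)=\lambda^{-1}t(x,v),\qquad t(gx,g_{\ast}v)=t(x,v). \label{t1}
\end{equation}
Along the trajectory of $iv$ we have
\begin{equation}
t(x_{s},v)=t(x,v)-s,\qquad t(x_{s},-v)=t(x,-v)+s. \label{t2}
\end{equation}

\begin{lemma}
\label{mod}Let $\fl$ be a finite dimensional real Lie algebra of vector fields
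on $X$, and let $\fm$ be an ideal consisting of complete fields. Let $L$ be the
simply connected group of $\fl$, and $M\subset L$ the connected normal subgroup
of $\fm$. Let $u\in\fl$ and $w\in\fm$. If $c(s)$ is a trajectory of $u$, then
$m(s)c(s)$ is a trajectory of $u+w$, where
\[
m(s)=\exp(s(u+w))\exp(-su)\in M.
\]
\end{lemma}

\textbf{Proof: }The group $M$ is simply connected, so it acts on $X$. For
$m\in M$ we have $m_{\ast}u=\Ad(m)u$, since both sides satisfy the same linear
differential equation along one parameter subgroups. The velocity of $m(s)c(s)$
is the value of the field
\[
\dot{m}m^{-1}+m_{\ast}u=\left(u+w-\Ad(m)u\right)+\Ad(m)u=u+w.
\]
Lemma \ref{mod} is proved. $\blacksquare$

Taking $\fl=\fg+i\fg$ and $\fm=\fn+i\fn$ we obtain:

\begin{corollary}
\label{class}The exit time $t(x,v)$ depends only on the class of $v$ in
$\fg/\fn$.
\end{corollary}

\subsection{The Minimum Principle}

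In the rest of this section $\fa$ is a non-zero abelian subalgebra of
$\fg/\fn$, $\fb\subset\fg$ is its preimage, and $\fb_{\C}=\fb\otimes\C$.

\begin{theorem}
\label{Min}Let $x(\zeta)\in X$ and $u(\zeta)\in\fb_{\C}$ be holomorphic in a
neighborhood of $\overline{\Delta}$. If $t(x(\zeta),\im u(\zeta))>1$ for
$|\zeta|=1$, then the same inequality holds on $\overline{\Delta}$.
\end{theorem}

\textbf{Proof: }We will use the following Theorem of Ivashkovich \cite{Iv}. For
projective targets it is the classical theorem of E. E. Levi.

\begin{theorem}
\label{Iv}A meromorphic map from a Hartogs figure to a compact K\"{a}hler
manifold extends meromorphically to the corresponding polydisk.
\end{theorem}

The subalgebra $\fm=\fb+i\fn$ of $\fl=\fb+i\fb$ contains $[\fl,\fl]$, so it is
an ideal. It consists of complete fields by Theorem \ref{Palais}. Denote by
$E(x,u)$ the point at time one of the trajectory of $u\in\fb_{\C}$ starting at
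$x$. By Lemma \ref{mod}, $E(x,u)$ is defined if and only if $t(x,\im u)>1$, and
\begin{equation}
E(x,u)=m(u)\,E(x,i\im u), \label{E}
\end{equation}
where $m:\fb_{\C}\rightarrow M$ is continuous. The map $E$ is holomorphic.

Suppose that the Theorem is false. Multiplying $u$ by the minimum of
$t(x(\zeta),\im u(\zeta))$, we may assume that this function is $\geq1$ on
$\overline{\Delta}$, is $>1$ on the circle, and equals $1$ at a point
$\zeta_{0}\in\Delta$. Consider the holomorphic map
\[
f(\zeta,w)=p\left(E(x(\zeta),u(\zeta)+w)\right)\in Y,\qquad w\in\fb_{\C}.
\]
Let $|w|$ be the maximum norm in a basis of $\fb$. The domain of $f$ is open.
It contains $A\times\{|w|<3\varepsilon\}$ for some $\varepsilon>0$ and some
annulus $A$ around the unit circle. It also contains the disks
\[
\Delta_{a,\delta}=\{(\zeta,a-\delta u(\zeta)):\zeta\in\overline{\Delta}\},
\qquad a\in\fb,\quad0<\delta<1.
\]
Choose $\delta_{0}\in(0,1)$ with $\delta_{0}|u|<\varepsilon$ on
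$\overline{\Delta}$ and put $w^{\prime}=w+\delta_{0}u(\zeta)$. In the
coordinates $(\zeta,w^{\prime})$ the domain of $f$ contains a Hartogs figure
for the polydisk $\Delta\times\{|w^{\prime}|<2\varepsilon\}$. By Theorem
\ref{Iv} we get a meromorphic map $\widetilde{f}$ from
$U=\Delta\times\{|w|<\varepsilon\}$ to $\overline{Y}$ which equals $f$ over
$A\cap\Delta$. By the identity theorem $\widetilde{f}=f$ near every disk
$\Delta_{a,\delta}$ on which $|w|<\varepsilon$.

Let $\Sigma\subset U$ be the analytic set of points at which $\widetilde{f}$ is
not holomorphic or has its value in $Z$. We claim that
\begin{equation}
(\zeta_{0},a)\in\Sigma\quad\text{for all }a\in\fb\text{ with }|a|<\varepsilon.
\label{real}
\end{equation}
Otherwise the path $f(\zeta_{0},a-\delta u(\zeta_{0}))$ has a limit in $Y$ as
$\delta\rightarrow0$. Since $p$ is a covering, its lift
$E(x(\zeta_{0}),a+(1-\delta)u(\zeta_{0}))$ has a limit in $X$. By (\ref{E}) the
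trajectory of $i\im u(\zeta_{0})$ starting at $x(\zeta_{0})$ then has a limit
as the time tends to $1$. So it can be prolonged beyond time $1$, contrary to
the choice of $\zeta_{0}$.

Since $\Sigma$ is analytic, (\ref{real}) implies that $\Sigma$ contains
$\{\zeta_{0}\}\times\{|w|<\varepsilon\}$. But for small $\delta$ the point
$(\zeta_{0},-\delta u(\zeta_{0}))$ is not in $\Sigma$, because
$\widetilde{f}=f$ near it. This is a contradiction. Theorem \ref{Min} is
proved. $\blacksquare$

\subsection{Convex Bodies and the Brunn-Minkowski Inequality}

\begin{definition}
For $x\in X$ we put $C_{x}=\{v\in\fa:t(x,v)>1\}$ and $B_{x}=C_{x}\cap(-C_{x})$.
\end{definition}

These sets contain $0$, and the condition $v\in C_{x}$ is open in $(x,v)$.

\begin{lemma}
\label{Mink}Let $x(\zeta)\in X$ be holomorphic near $\overline{\Delta}$. Divide
the unit circle into closed arcs $I_{1},\dots,I_{m}$ of lengths
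$2\pi\lambda_{1},\dots,2\pi\lambda_{m}$. If $v_{j}\in C_{x(\zeta)}$ for all
$\zeta\in I_{j}$, then $\sum\lambda_{j}v_{j}\in C_{x(0)}$. In particular
$C_{x}$ and $B_{x}$ are convex.
\end{lemma}

\textbf{Proof: }Lift the $v_{j}$ to $\fb$. For some $\eta>0$ we have
$t(x(\zeta),v_{j})>1+\eta$ on $I_{j}$. Choose a continuous function
$0\leq\chi_{j}\leq1+\eta$ on the circle, supported in the interior of $I_{j}$
and with mean value $\lambda_{j}$. Then $v=\sum\chi_{j}v_{j}$ satisfies
$t(x(\zeta),v(\zeta))>1$ on the circle. A Fej\'{e}r mean of $v$ of high order
satisfies the same inequality and has the same mean value. It is the boundary
value of $\im u$ for a polynomial $u$ with values in $\fb_{\C}$. Now
$\im u(0)=\sum\lambda_{j}v_{j}$ and Theorem \ref{Min} applies. Convexity is the
case of a constant $x(\zeta)$. $\blacksquare$

We call a function $X\rightarrow(0,\infty]$ \emph{plurisuperharmonic} if it is
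lower semicontinuous and its value at the center of each holomorphic disk is at
least its mean over the boundary. Such a function is either identically
$\infty$ or finite almost everywhere.

\begin{proposition}
\label{super}Let $k=\dim\fa$. The following functions of $x$ are
plurisuperharmonic: \textbf{a.} $t(x,v)$ for any $v\in\fg$, \textbf{b.}
$h_{\ell}(x)=\sup_{B_{x}}\ell$ for any non-zero $\ell\in\fa^{\ast}$, and
\textbf{c.} $\nu(x)=\vol(B_{x})^{1/k}$.
\end{proposition}

\textbf{Proof: }For an open convex set $B$ containing $0$, let $q(B)$ denote
either $\sup_{B}\ell$ or $\vol(B)^{1/k}$. The function $q$ is monotone and is
continuous under increasing unions. It satisfies
\begin{equation}
q\left(\sum\lambda_{j}B_{j}\right)\geq\sum\lambda_{j}q(B_{j}). \label{BM}
\end{equation}
In the second case this is the Brunn-Minkowski inequality. A compact subset of
$B_{x}$ lies in $B_{x^{\prime}}$ for $x^{\prime}$ near $x$, so $q(B_{x})$ is
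lower semicontinuous.

Given a holomorphic disk $x(\zeta)$, divide the circle into $2^{m}$ equal arcs
$I_{j}$ and put $B_{j}=\bigcap_{\zeta\in I_{j}}B_{x(\zeta)}$. These are open
convex sets. Lemma \ref{Mink} and (\ref{BM}) give
\[
q(B_{x(0)})\geq2^{-m}\sum_{j}q(B_{j}).
\]
If $\zeta$ is not a point of division, the sets $B_{j}$ with $\zeta\in I_{j}$
increase to $B_{x(\zeta)}$ as $m\rightarrow\infty$. The monotone convergence
theorem proves \textbf{b} and \textbf{c}.

The same argument applies to $C_{x}$ in place of $B_{x}$. If $v\notin\fn$, take
for $\fa$ the line spanned by $v$ and take $\ell(v)=1$. Then
$t(x,v)=\sup_{C_{x}}\ell$. If $v\in\fn$, then $t(\cdot,v)\equiv\infty$.
Proposition \ref{super} is proved. $\blacksquare$

\section{The Complexification Theorem}

\subsection{Automorphic Plurisuperharmonic Functions}

The set $Z$ has finite Hausdorff measure in real codimension two, so it has
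zero capacity. Thus there are functions $\eta_{j}\in C_{c}^{\infty}(Y)$ with
$0\leq\eta_{j}\leq1$, equal to $1$ on any given compact set for large $j$, such
that
\begin{equation}
\int_{Y}|d\eta_{j}|^{2}\,\omega^{n}\rightarrow0. \label{cut}
\end{equation}
The next Lemma is a standard consequence.

\begin{lemma}
\label{Liou}Let $\nu:X\rightarrow(0,\infty]$ be plurisuperharmonic. Suppose
that $\nu(\gamma x)=\chi(\gamma)\nu(x)$ for a character
$\chi:\Gamma\rightarrow\R_{>0}$. Then $\nu$ is constant.
\end{lemma}

\textbf{Proof: }We may assume that $\nu\not\equiv\infty$. Since $\omega$ is
K\"{a}hler, $\nu$ is superharmonic for the Laplace-Beltrami operator. So
$\nu_{m}=\min(\nu,m)$ is a supersolution of class $W_{loc}^{1,2}$, locally
bounded away from zero. Testing it against $\varphi/\nu_{m}$, where
$\varphi\geq0$ is smooth with compact support, we get
\begin{equation}
\int\varphi\,|d\log\nu_{m}|^{2}\leq\int\langle d\log\nu_{m},d\varphi\rangle.
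\label{Cac}
\end{equation}
Taking for $\varphi$ a square, we see that the forms $d\log\nu_{m}$ are bounded
in $L_{loc}^{2}$. Hence $\beta=d\log\nu$ lies in $L_{loc}^{2}$ and satisfies
(\ref{Cac}). The form $\beta$ descends to $Y$, and by a partition of unity so
does the inequality. With $\varphi=\eta_{j}^{2}$ it gives
\[
\int_{Y}\eta_{j}^{2}|\beta|^{2}\leq4\int_{Y}|d\eta_{j}|^{2}\rightarrow0.
\]
So $\beta=0$. Lemma \ref{Liou} is proved. $\blacksquare$

\subsection{Semisimplicity}

\begin{theorem}
\label{Semi}The Lie algebra $\fg/\fn$ is zero or semisimple without compact
factors.
\end{theorem}

\textbf{Proof: }The proof is based on two lemmas.

\begin{lemma}
\label{abel}The Lie algebra $\fg/\fn$ has no non-zero $\Gamma$-invariant
abelian subalgebra.
\end{lemma}

\textbf{Proof: }Let $\fa$ be such a subalgebra. We first show that $B_{x}$ is
bounded for almost all $x$. By Proposition \ref{super}, if $h_{\ell}$ is finite
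at one point, then it is finite almost everywhere. So the functionals $\ell$
which are bounded on at least one $B_{x}$ form a linear subspace
$W\subset\fa^{\ast}$. Suppose that $v\in\fa$ is annihilated by $W$. If
$v\notin B_{x}$ for some $x$, there is a functional $\ell$ with $\ell<\ell(v)$
on $B_{x}$. Then $\ell\in W$ and $\ell(v)>0$, which is impossible. So the
annihilator of $W$ lies in every $B_{x}$. Its elements are therefore classes of
$\C$-complete fields, that is, zero. Hence $W=\fa^{\ast}$, and $B_{x}$ is
bounded for almost all $x$.

By (\ref{t1}) the function $\nu=\vol(B_{x})^{1/k}$ satisfies
\[
\nu(\gamma x)=|\det(\gamma_{\ast}|_{\fa})|^{1/k}\,\nu(x).
\]
Proposition \ref{super} and Lemma \ref{Liou} imply that $\nu$ is a finite
positive constant.

Fix $x$ such that $B_{x}$ is bounded, and $v\in\fb$ with $T=t(x,v)<\infty$. The
trajectory $x_{s}$ of $iv$ is defined on $(-\delta,T)$ for some $\delta>0$, and
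$r+is\mapsto\exp(rv)x_{s}$ is a holomorphic map of a strip to $X$. Since
$\exp(rv)$ acts trivially on $\fa$, we have $t(\exp(rv)x_{s},w)=t(x_{s},w)$ for
$w\in\fa$. By Proposition \ref{super} the function $s\mapsto t(x_{s},w)$ is
either identically $\infty$ or positive and concave on $(-\delta,T)$. Hence
$t(x_{s},w)\leq(1+T/\delta)\,t(x,w)$ for $0\leq s<T$, which means that
\[
B_{x_{s}}\subset(1+T/\delta)\,B_{x}.
\]
On the other hand $(T-s)v\notin B_{x_{s}}$ by (\ref{t2}). So, for a fixed
Euclidean norm on $\fa$, the symmetric convex set $B_{x_{s}}$ lies in a slab of
width at most $2(T-s)|v|$. It follows that $\nu(x_{s})\rightarrow0$ as
$s\rightarrow T$. This is a contradiction. Lemma \ref{abel} is proved.
$\blacksquare$

\begin{lemma}
\label{comp}No non-zero $\Gamma$-invariant subspace of $\fg/\fn$ carries a
$\Gamma$-invariant norm.
\end{lemma}

\textbf{Proof: }Let $m(x)$ be the minimum of $t(x,v)$ over the unit sphere of
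such a subspace. By compactness of the sphere $m$ is positive and lower
semicontinuous. So it is plurisuperharmonic, and it is constant by Lemma
\ref{Liou}. No unit vector is the class of a $\C$-complete field, so
$t(x,v)<\infty$ for some $x$ and some unit vector $v$. Then (\ref{t2}) shows
that $m$ takes arbitrarily small values. This is a contradiction.
$\blacksquare$

If the radical of $\fg/\fn$ were not zero, the last non-zero term of its
derived series would contradict Lemma \ref{abel}. So $\fg/\fn$ is semisimple.
The sum of its compact simple ideals is $\Gamma$-invariant, and the Killing
form is definite on it. It is zero by Lemma \ref{comp}. Theorem \ref{Semi} is
proved. $\blacksquare$

\begin{corollary}
\label{RC}Every complete holomorphic vector field on $Y$ is $\C$-complete.
Every connected real Lie group of biholomorphisms of $Y$ is contained in a
complex Lie group acting holomorphically on $Y$.
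\end{corollary}

\textbf{Proof: }For the first statement apply Theorem \ref{Semi} to $X=Y$ and
$\fg=\R v$. For the second apply Theorem \ref{Palais} to $\fg+i\fg$.
$\blacksquare$

\section{Lattices, VHS and Equivariant Period Maps}

From now on $Y$ is quasi-projective, $\overline{Y}$ is projective, and $Z$ is a
divisor with normal crossings. We assume that $X$ is the universal covering and
that $\Gamma_{0}=\Gamma\cap G$ is a lattice in $G$.

\subsection{The Monodromy Representation}

Let $\fr$ be the smallest ideal of $\fg$ such that $\fs=\fg/\fr$ is semisimple
without compact factors. Theorem \ref{Semi} says that $\fr\subset\fn$. Let $S$
be the adjoint group of $\fs$. We have homomorphisms
\[
\Ad:G\rightarrow S,\qquad\rho:\Gamma\rightarrow\Aut(\fs),
\]
which agree on $\Gamma_{0}$. The kernel of the first is an amenable Lie group.
So $R=\Gamma_{0}\cap\ker\rho$ is an amenable normal subgroup of $\Gamma$.

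By theorems of Auslander and Wang, $\rho(\Gamma_{0})$ is a lattice in $S$. See
\cite{Ra}, Chapters V and VIII, and \cite{Ge}. It is Zariski dense by Borel's
density theorem, so its normalizer is discrete. Hence it has finite index in
$\rho(\Gamma)$. A lattice in $S$ is virtually a product of torsion free
irreducible lattices. So, after replacing $Y$ by a finite unramified covering,
we may assume that
\begin{equation}
S=S_{1}\times\dots\times S_{r},\qquad\rho(\Gamma)=\rho(\Gamma_{0})=\Lambda
_{1}\times\dots\times\Lambda_{r}, \label{prod}
\end{equation}
where $\Lambda_{j}$ is a torsion free irreducible lattice in $S_{j}$. We write
$\fs_{j}$ and $\rho_{j}$ for the corresponding components of $\fs$ and $\rho$.
We call $S_{j}$ \emph{small} if it is $\mathrm{PSL}_{2}(\R)$ or
$\mathrm{PSL}_{2}(\C)$. In that case we may also assume, by Selberg's lemma,
that $\Lambda_{j}$ lifts to $\mathrm{SL}_{2}(\C)$.

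Let $V$ be a simple ideal of $\fs_{j}\otimes\C$ and let
$\mathbf{S}=\Aut^{0}(V)$. Then $\rho_{j}$ induces a Zariski dense homomorphism
$\rho_{V}:\Gamma\rightarrow\mathbf{S}$. We regard $V$ as an irreducible local
system on $Y$. By a VHS we mean a polarized complex variation of Hodge
structure.

\begin{theorem}
\label{alt}Either $V$ underlies a VHS, or $S_{j}$ is small and $\rho_{j}$
factors through a morphism from $Y$ to an orbicurve.
\end{theorem}

\textbf{Proof: }We will use four known results.

\begin{enumerate}
\item If $S_{j}$ is not small, then $H^{1}(\Lambda_{j},\fs_{j})=0$. See
\cite{We} for uniform lattices, \cite{GR} for rank one and \cite{Ma}, Chapter
IX, for higher rank. By Weil's criterion every small deformation of
$\Lambda_{j}\rightarrow\mathbf{S}$ is then conjugate to it.

\item The Zariski dense homomorphisms form an open subset of
$\Hom(\Gamma,\mathbf{S})$. See \cite{AB}, Proposition 8.2.

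\item A Zariski dense homomorphism $\pi_{1}(Y)\rightarrow\mathbf{S}$ which is
conjugate to all nearby homomorphisms underlies a VHS. This is due to Simpson
\cite{Si} for projective $Y$ and to Mochizuki \cite{Moc}, Chapter 10, in
general. See also \cite{CDY}, Theorem 5.8.

\item A Zariski dense homomorphism $\pi_{1}(Y)\rightarrow\mathrm{SL}_{2}(\C)$
factors projectively through an orbicurve, or through a tautological
representation of a polydisk Shimura orbifold. This is due to Corlette and
Simpson \cite{CS} and to Loray, Pereira and Touzet \cite{LPT}, Corollary B.
\end{enumerate}

Tautological representations underlie a VHS, so the fourth result settles the
case of a small $S_{j}$. Suppose that $S_{j}$ is not small, and let
$\rho^{\prime}:\Gamma\rightarrow\mathbf{S}$ be close to $\rho_{V}$. It is
Zariski dense. By the Tits alternative $\rho^{\prime}(R)$ is virtually
solvable. Its Zariski closure is normal in the simple group $\mathbf{S}$, so it
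is trivial. Put
\[
\Gamma_{j}=\{\gamma\in\Gamma_{0}:\rho(\gamma)\in\Lambda_{j}\}.
\]
This is a normal subgroup of $\Gamma$ with $\Gamma_{j}/R=\Lambda_{j}$. By the
first result we may conjugate $\rho^{\prime}$ so that it equals $\rho_{V}$ on
$\Gamma_{j}$. Then for each $\gamma\in\Gamma$ the element
$\rho_{V}(\gamma)^{-1}\rho^{\prime}(\gamma)$ centralizes the Zariski dense
group $\rho_{V}(\Gamma_{j})$. So $\rho^{\prime}=\rho_{V}$, and the third result
applies. Theorem \ref{alt} is proved. $\blacksquare$

\subsection{The Schwarz Lemma and Equivariance}

\begin{theorem}
\label{VHS}Suppose that $V$ underlies a VHS. Let $\fh$ be the simple factor of
$\fs_{j}$ that corresponds to $V$. Then $\fh=\aut(D_{V})$ for a bounded
symmetric domain $D_{V}$, and there is a holomorphic map $X\rightarrow D_{V}$
which is equivariant under $G$ and $\Gamma$.
\end{theorem}

\textbf{Proof: }On $X$ the local system is the constant space $V$. We denote
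the Hodge decomposition by $V=\bigoplus V^{p}(x)$ and the flat Hermitian
polarization by $Q$. Let $P(x)$ be the operator which acts on $V^{p}(x)$ as
multiplication by $p$. The flat connection decomposes as
$\mathcal{D}+\theta+\theta^{\ast}$, where $\mathcal{D}$ preserves $P$ and the
Hodge metric, and $\theta$ is the Higgs field. Thus $[P,\theta]=-\theta$ and
$[P,\theta^{\ast}]=\theta^{\ast}$. By Borel's density theorem $Q$ is invariant
under $S_{j}$.

\begin{lemma}
\label{equi}We have $V^{p}(gx)=\Ad(g)V^{p}(x)$ for all $g\in G$ and $x\in X$.
\end{lemma}

\textbf{Proof: }For $g\in G$ the spaces $V_{g}^{p}(x)=\Ad(g)^{-1}V^{p}(gx)$
define another VHS $V_{g}$ on $X$. It depends only on the coset $\Gamma_{0}g$,
and
\begin{equation}
V_{\gamma g\gamma^{-1}}^{p}(\gamma x)=\rho_{V}(\gamma)V_{g}^{p}(x)\quad
\text{for }\gamma\in\Gamma. \label{cov}
\end{equation}
The identity of $V$ is a flat section $e$ of the VHS $\Hom(V,V_{g})$. Let
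$\Theta$ be the Higgs field of this VHS. Put $N=\Vert e\Vert^{2}$ in the Hodge
norm, and $u_{g}=\log(1+N)$. On a holomorphic disk with coordinate $\zeta$ the
flatness of $e$ gives
\[
\frac{\partial N}{\partial\zeta}=-2\langle\Theta e,e\rangle,\qquad
\frac{\partial^{2}N}{\partial\zeta\partial\overline{\zeta}}=2\Vert\Theta
e\Vert^{2}+2\Vert\Theta^{\ast}e\Vert^{2}.
\]
Since $|\langle\Theta e,e\rangle|^{2}\leq N\min(\Vert\Theta e\Vert^{2}
,\Vert\Theta^{\ast}e\Vert^{2})$, we obtain
\begin{equation}
\left\vert\frac{\partial u_{g}}{\partial\zeta}\right\vert\leq2\Vert\Theta
\Vert,\qquad\frac{\partial^{2}u_{g}}{\partial\zeta\partial\overline{\zeta}}
\geq\frac{2\Vert\Theta e\Vert^{2}+2\Vert\Theta^{\ast}e\Vert^{2}}{(1+N)^{2}}.
\label{Boch}
\end{equation}

By the Schwarz Lemma of Griffiths and Schmid \cite{GS}, the Higgs field of a
VHS on $\Delta$ is bounded at the origin by a constant which depends only on
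the Hodge numbers. Cover $Y$ by finitely many charts
$(\Delta^{\ast})^{l}\times\Delta^{n-l}$ of $\overline{Y}$. Disks in these
charts lift to $X$. So on slightly smaller charts
\begin{equation}
|du_{g}|_{\omega}^{2}\leq c\left(1+\sum_{i=1}^{l}\frac{1}{|z_{i}|^{2}\log
^{2}|z_{i}|}\right), \label{Schw}
\end{equation}
where $c$ depends neither on $g$ nor on the sheet of $X$. The right hand side
is integrable.

Let $\mu$ be the invariant probability measure on $\Gamma_{0}\backslash G$. It
is preserved under conjugation by $\Gamma$. By (\ref{cov}) and (\ref{Schw}) the
form
\[
\alpha=\int_{\Gamma_{0}\backslash G}d^{c}u_{g}\,d\mu(g)
\]
is well defined, descends to $Y$ and is square integrable there. By Fubini's
theorem $d\alpha\wedge\omega^{n-1}$ is the average of the positive measures
$dd^{c}u_{g}\wedge\omega^{n-1}$. From (\ref{cut}) we get
\[
\int_{Y}\eta_{m}\,d\alpha\wedge\omega^{n-1}=-\int_{Y}d\eta_{m}\wedge
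\alpha\wedge\omega^{n-1}\rightarrow0.
\]
So $dd^{c}u_{g}=0$ for almost all $g$, and by continuity for all $g$. Now
(\ref{Boch}) gives $\Theta e=\Theta^{\ast}e=0$. This means that $V$ and $V_{g}$
have the same $\theta$ and the same $\theta^{\ast}$, and hence the same
$\mathcal{D}$.

Let $P_{g}$ be the grading operator of $V_{g}$. The difference $P_{g}-P$ is
$\mathcal{D}$-parallel and commutes with $\theta$ and $\theta^{\ast}$, so it is
flat. Thus it belongs to the space $\mathcal{A}$ of constant endomorphisms of
$V$ which commute with $\theta$ and $\theta^{\ast}$ at all points. The elements
of $\mathcal{A}$ are $\mathcal{D}$-parallel, so the Hodge metric on
$\mathcal{A}$ does not depend on $x$. Hence $\Gamma$ preserves $\mathcal{A}$
and this metric, and by Borel's density theorem so does $S_{j}$. As $S_{j}$ has
no compact factors, it acts trivially on $\mathcal{A}$. By Schur's lemma
$P_{g}-P$ is a scalar. Its trace is zero, so $P_{g}=P$. Lemma \ref{equi} is
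proved. $\blacksquare$

\textbf{The end of the proof of Theorem \ref{VHS}: }We begin as in \cite{Si},
Section 4. Let $\mathcal{I}$ be the space of $\Gamma$-invariant elements of
$\Hom(V\otimes V,V)$. It contains the Lie bracket and is fixed by $\mathbf{S}$,
so its annihilator in $\mathfrak{gl}(V)$ is $\ad V$. By the theorem of the
fixed part (\cite{Sch}, \cite{Del}) the operator $P(x)$ preserves
$\mathcal{I}$. So it normalizes $\ad V$. After a shift of the indices we may
therefore write
\[
P(x)=\ad z(x),\qquad z(x)\in V.
\]

The algebra $\fh$ embeds in $V$ and spans it over $\C$. Differentiating Lemma
\ref{equi} and using Griffiths transversality, we find that the Hodge
filtration satisfies $[w,F^{p}(x)]\subset F^{p-1}(x)$ for $w\in\fh$, and hence
for all $w\in V$. Since $z(x)\in F^{0}(x)$, we get $V^{p}(x)=0$ for $p\leq-2$.
The Killing form $\kappa$ gives the same for $p\geq2$.

Let $\mathfrak{u}$ be the real subspace of those $w\in V$ for which $\ad w$
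preserves $Q$. It contains $\fh$ and $iz(x)$, and
$\mathfrak{u}\cap i\mathfrak{u}=0$. So $\mathfrak{u}=\fh$ is a real form of
$V$, and $Q$ is a multiple of $\kappa(v,\overline{w})$. The positivity of the
Hodge metric now says that $\exp(\pi i\ad z(x))$ is a Cartan involution of
$\fh$. The element $iz(x)$ is central in the corresponding maximal compact
subalgebra, and it defines a complex structure on the orthogonal complement.
Thus $\fh$ is of Hermitian type.

Such elements form at most two closed adjoint orbits, which differ by a sign.
Since $X$ is connected, $iz(x)$ stays in one of them. The Hodge filtration is
the Borel embedding of this orbit, as a bounded symmetric domain $D_{V}$, in a
flag manifold. So $x\mapsto F^{\bullet}(x)$ is a holomorphic map to $D_{V}$. It
is $G$-equivariant by Lemma \ref{equi}. Theorem \ref{VHS} is proved.
$\blacksquare$

\subsection{Representations That Come from Curves}

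\begin{theorem}
\label{curve}Suppose that $S_{j}$ is small, that $\fs_{j}$ is not contained in
$\fn/\fr$, and that $\rho_{j}$ factors through an orbicurve. Then
$S_{j}=\Aut(\Delta)$, and there is a holomorphic map $X\rightarrow\Delta$ which
is equivariant under $G$ and $\Gamma$.
\end{theorem}

\textbf{Proof: }Stein factorization gives a surjective morphism
$f:Y\rightarrow C$ to a smooth curve, with connected general fibre $Y_{c}$,
such that $\rho_{j}$ is trivial on $\pi_{1}(Y_{c})$. Let $C^{0}$ be a Zariski
open set over which $f$ is smooth and topologically locally trivial. To each
point $a\in C\setminus C^{0}$ attach the greatest common divisor $m_{a}$ of the
multiplicities in its fibre. The group $\Gamma$ is the quotient of
$\pi_{1}(f^{-1}(C^{0}))$ by the loops around the components of the removed
fibres. Hence the quotient of $\Gamma$ by the image of $\pi_{1}(Y_{c})$ is the
fundamental group of the orbifold $(C,m_{a})$.

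This group maps onto $\Lambda_{j}$, so the orbifold is uniformized by $\Delta$.
The morphism $f$ lifts to a $\Gamma$-equivariant holomorphic map
$\phi:X\rightarrow\Delta$. Let $\Delta^{0}$ and $X^{0}$ be the preimages of
$C^{0}$. The fibres of $\phi$ over $\Delta^{0}$ are connected. Each is a Galois
covering of some $Y_{c}$ whose group lies in $\ker\rho_{j}$.

For a non-zero $v\in\fs_{j}$ put
\[
T_{v}(x)=\min(t(x,v),t(x,-v)).
\]
This makes sense by Corollary \ref{class}, since $\fr\subset\fn$. The function
$T_{v}$ is plurisuperharmonic and invariant under $\ker\rho_{j}$. By Lemma
\ref{Liou}, applied to $Y_{c}$, it is constant on the fibres of $\phi$ in
$X^{0}$. As $\fs_{j}$ is simple, $v\notin\fn/\fr$. So $T_{v}$ is finite almost
everywhere, and by (\ref{t2}) it is not constant on any non-empty open set.

Let $g\in G$. By (\ref{t1}) we have $T_{v}=T_{\Ad(g)v}\circ g$. So on the dense
open set $X^{0}\cap g^{-1}X^{0}$ the function $T_{v}$ is a function of $\phi$
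alone, and also a function of $\phi\circ g$ alone. This forces
$d\phi\wedge d(\phi\circ g)=0$. Hence $\phi\circ g=\psi(g)\circ\phi$ for a
bounded holomorphic function $\psi(g)$ on $\Delta^{0}$, which extends to
$\Delta$. We obtain a continuous homomorphism $\psi:G\rightarrow\Aut(\Delta)$.

Its differential vanishes on $\fn$ by Liouville's theorem, so it factors
through $\fs$. It does not vanish on $v$, since otherwise $T_{v}$ would be
constant along the trajectories in (\ref{t2}) which start in $X^{0}$. So it
maps $\fs_{j}$ isomorphically onto $\aut(\Delta)$. It kills the other ideals of
$\fs$, because they commute with $\fs_{j}$. Finally, the action of
$\gamma\in\Gamma$ on $\Delta$ induces $\rho_{j}(\gamma)$ on $\aut(\Delta)$, so
it is the action of $\rho_{j}(\gamma)$. Theorem \ref{curve} is proved.
$\blacksquare$

\section{The Splitting Theorem}

\subsection{Construction of the Product Structure}

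\begin{theorem}
\label{Split}Let $X$ be the universal covering of a quasi-projective manifold
$Y$, and suppose that Condition \ref{Lat} holds. Then there are a bounded
symmetric domain $D$ and a surjective holomorphic submersion
$\Phi:X\rightarrow D$ with the following properties: \textbf{A.} $\Phi$ is
equivariant under $G$ and $\Gamma$, and it induces an isomorphism
$\fg/\fn\cong\aut(D)$. \textbf{B.} $\Phi$ descends to a smooth algebraic
morphism with connected fibres from a finite unramified covering of $Y$ onto
$\Lambda\backslash D$, where $\Lambda$ is a torsion free lattice. \textbf{C.}
For $u\in\fg+i\fg$ every trajectory of $\Phi_{\ast}u$ in $D$ lifts to a
trajectory of $u$, starting at any given point of the fibre. \textbf{D.} If $F$
is a fibre of $\Phi$, then $X$ is biholomorphic to $D\times F$ over $D$.
\end{theorem}

\textbf{Proof: }We first pass to a finite covering for which (\ref{prod})
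holds. Let $J$ be the set of indices $j$ such that $\fs_{j}$ is not contained
in $\fn/\fr$. We apply Theorems \ref{alt}, \ref{VHS} and \ref{curve} to every
simple factor of $\bigoplus_{j\in J}\fs_{j}$ and take the product of the
resulting maps. We get an equivariant holomorphic map $\Phi:X\rightarrow D$
with
\[
\aut(D)=\bigoplus_{j\in J}\fs_{j}.
\]
The group $G$ is transitive on $D$, so $\Phi$ is a surjective submersion and a
locally trivial $C^{\infty}$ fibration. Its fibres are connected, since $D$ is
contractible. The kernel of $\Phi_{\ast}:\fg\rightarrow\aut(D)$ lies in $\fn$
by the definition of $J$. It contains $\fn$ because $D$ is bounded.

Put $\Lambda=\prod_{j\in J}\Lambda_{j}$. The manifold $\Lambda\backslash D$ is
quasi-projective, and every holomorphic map to it from a quasi-projective
manifold is algebraic. For arithmetic factors see \cite{BB} and \cite{Bo}. The
other factors are ball quotients by \cite{Ma}, and for them see \cite{Mok} and
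\cite{Den}. This proves \textbf{B}.

\begin{lemma}
\label{time}Let $t_{D}$ be the exit time on $D$. Then
$t(x,v)=t_{D}(\Phi(x),\Phi_{\ast}v)$ for all $x\in X$ and $v\in\fg$.
\end{lemma}

\textbf{Proof: }By \textbf{B} each fibre of $\Phi$ is a Galois covering of a
quasi-projective manifold, and its deck group acts trivially on $\fg/\fn$. By
Corollary \ref{class}, Proposition \ref{super} and Lemma \ref{Liou}, the
function $t(\cdot,v)$ is constant on the fibres. So $t(x,v)=b(\Phi(x))$, where
$b$ is positive and lower semicontinuous on $D$. Clearly $T=t(x,v)$ is at most
$t_{D}(\Phi(x),\Phi_{\ast}v)$. If it were smaller, $\Phi(x_{s})$ would stay in
a compact subset of $D$ as $s\rightarrow T$, while $b(\Phi(x_{s}))=T-s$ would
tend to zero. This is impossible. $\blacksquare$

Since $D$ is bounded, Lemma \ref{time} shows that the isotropy algebra of
$\Phi(x)$ is
\[
\{v\in\fg:t(x,v)=t(x,-v)=\infty\}.
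\]
A point of $D$ is determined by its isotropy algebra. So by (\ref{t1}) the
original group $\Gamma$ permutes the fibres of $\Phi$. This completes the proof
of \textbf{A}.

\textbf{Proof of C: }Let $\fl=\fg+i\fg$ and choose a real basis
$u_{1},\dots,u_{N}$ of $\fl$ in $\fg\cup i\fg$. These fields have property
\textbf{C} by Lemma \ref{time}. Denote their local flows by $\varphi_{a}^{k}$.
For $u\in\fl$ and small $s$ we can write, in the simply connected group of
$\fl$,
\begin{equation}
\exp(su)=\exp(a_{1}(s)u_{1})\cdots\exp(a_{N}(s)u_{N}),\qquad a_{k}(0)=0.
\label{second}
\end{equation}
Let $K\subset D$ be compact. There is an $\varepsilon>0$ such that
\[
c(s)=\varphi_{a_{1}(s)}^{1}\circ\dots\circ\varphi_{a_{N}(s)}^{N}(x)
\]
is defined for $|s|<\varepsilon$ and all $x\in\Phi^{-1}(K)$, since the
corresponding composition is defined in $D$. The flow $\varphi_{a}^{k}$ acts on
$\fl$ by $\Ad(\exp(au_{k}))$ wherever it is defined. So the velocity of $c$ is
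the value of the right logarithmic derivative of (\ref{second}), which is $u$.
Thus every trajectory of $u$ starting over $K$ exists for time $\varepsilon$.
This implies \textbf{C}.

\textbf{Proof of D: }Let $D\subset\C^{m}$ be the Harish-Chandra realization. It
is convex and contains $0$, and the fields $\partial/\partial z_{k}$ lie in
$\aut(D)+i\,\aut(D)$. Choose $w_{k}\in\fl$ with
$\Phi_{\ast}w_{k}=\partial/\partial z_{k}$, and put $F=\Phi^{-1}(0)$. As
before, $E(x,u)$ is the point at time one of the trajectory of $u$. By
\textbf{C} the holomorphic maps
\[
(z,y)\mapsto E\left(y,\sum z_{k}w_{k}\right),\qquad x\mapsto\left(\Phi
(x),\,E\left(x,-\sum\Phi_{k}(x)w_{k}\right)\right)
\]
are defined on all of $D\times F$ and on all of $X$ respectively. They are
inverse to each other. Theorem \ref{Split} is proved. $\blacksquare$

\subsection{Some Applications}

The first application describes the quasi-projective manifolds which are
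lattice quotients of homogeneous spaces of real Lie groups. No assumption is
made on the isotropy group.

\begin{corollary}
In Theorem \ref{Split} suppose that $G$ is transitive on $X$. Then $X$ is the
product of a bounded symmetric domain and a homogeneous space of a complex Lie
group.
\end{corollary}

\textbf{Proof: }The stabilizer $G_{0}\subset G$ of $0\in D$ is connected and
acts transitively on $F$. By Lemma \ref{time} the elements of its Lie algebra
restrict to $\C$-complete fields on $F$. Now apply Theorem \ref{Palais}.
$\blacksquare$

In general $G$ does not preserve the second projection of $D\times F$. It does
under a weak hypothesis on entire curves.

\begin{corollary}
In Theorem \ref{Split} suppose that the union of the non-constant entire curves
is not dense in $Y$ for the classical topology. Then $G=\Aut^{0}(D)$, and a
finite unramified covering of $Y$ is biholomorphic to the product of
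$\Lambda\backslash D$ and a quasi-projective manifold.
\end{corollary}

\textbf{Proof: }If $G_{0}$ acted non-trivially on $F$, entire curves would be
dense in $F$ by Lemma \ref{time}, and their translates by $G$ would be dense in
$X$. So $G_{0}$ fixes $F$ pointwise. The kernel of $G\rightarrow\Aut^{0}(D)$ is
normal and lies in $G_{0}$, so it fixes $X$ pointwise and is trivial.

The map $(gG_{0},y)\mapsto gy$ is a diffeomorphism $D\times F\rightarrow X$,
holomorphic in $y$. The tangent space of the orbit $Gy$ at $y\in F$ is the sum
of the non-trivial isotypic components of $T_{y}X$ under the compact group
$G_{0}$. So it is a complex subspace. Hence the orbits are holomorphic sections
of $\Phi$, and our map is biholomorphic. After the reduction (\ref{prod}) we
have $\Gamma=\Gamma_{0}\times\ker\rho$, where $\Gamma_{0}=\Lambda$ acts only on
$D$ and $\ker\rho$ acts only on $F$. The quotient of $F$ is quasi-projective by
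Theorem \ref{Split}. $\blacksquare$

\begin{corollary}
A Kobayashi hyperbolic quasi-projective manifold $Y$ has only finitely many
holomorphic automorphisms.
\end{corollary}

\textbf{Proof: }The Lie group $\Aut(Y)$ is discrete by Corollary \ref{RC},
since $Y$ contains no entire curves. By Appendix I, applied to the trivial
covering, it has finite Haar measure. $\blacksquare$

\section{Appendix I. Finite Volume and the Lattice Condition}

The next Lemma is known for isometry groups of complete Riemannian metrics. See
\cite{FW2} and \cite{KLW}. Here $X\rightarrow Y$ is any Galois covering.

\begin{lemma}
\label{vol}Let $A$ be a Lie group which acts properly on $X$ and contains
$\Gamma$. Suppose that $A$ preserves a Borel measure $\mu$ which is positive on
non-empty open sets and gives $Y$ finite volume. Then $\Gamma$ is a lattice in
$A$, and $\Gamma\cap A^{0}$ is a lattice in the identity component $A^{0}$.
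\end{lemma}

\textbf{Proof: }Let $m$ be a left Haar measure on $A$. Let
$\mathcal{F}\subset A$ and $\mathcal{E}\subset X$ be Borel fundamental domains
for $\Gamma$, and let $B\subset X$ be non-empty, open and relatively compact.
The set $\{(a,x):x\in aB\}$ is invariant under the diagonal action of $\Gamma$.
Computing the volume of its quotient in two ways we get
\[
m(\mathcal{F})\mu(B)=\int_{\mathcal{E}}m\{a:x\in aB\}\,d\mu(x)\leq
\mu(\mathcal{E})\,m\{a:aB\cap B\neq\emptyset\}<\infty.
\]
So $\Gamma\backslash A$ has finite measure. Right translations multiply this
measure by constants, so they preserve it. Finally
$(\Gamma\cap A^{0})\backslash A^{0}$ is an open subset of
$\Gamma\backslash A$. Lemma \ref{vol} is proved. $\blacksquare$

The isometry group of a connected locally compact metric space acts properly.
So Lemma \ref{vol} applies to the holomorphic isometries of the lift of any
Hermitian metric of finite volume on $Y$, complete or not. It also applies to
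$\Aut(X)$ when $Y$ is quasi-projective and Kobayashi hyperbolic. In this case
we take for $\mu$ the $2n$-dimensional Hausdorff measure of the Kobayashi
distance. It is positive on open sets, and it is finite on $Y$ by comparison
with the Poincar\'{e} metric on the charts
$(\Delta^{\ast})^{l}\times\Delta^{n-l}$. See \cite{Ko}.

\section{Appendix II. Examples and Counter Examples}

\textbf{1. The boundary must be analytic.} Let $Y$ be the complement in
$\mathbb{CP}^{2}$ of the closed unit ball of $\C^{2}$. Every point of $Y$ lies
on a projective line contained in $Y$, and any two lines meet. So all
plurisubharmonic functions on $Y$ are constant. The field
$i(z_{1}\partial/\partial z_{1}+z_{2}\partial/\partial z_{2})$ is complete on
$Y$, but it is not $\C$-complete.

\textbf{2. The compactification must be K\"{a}hler.} An Inoue surface $S_{M}$
is a compact quotient of $\mathbb{H}\times\C$ by a group
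$\mathbb{Z}^{3}\rtimes\mathbb{Z}$, where $\mathbb{H}$ is the upper half plane.
See \cite{In}. This group normalizes the group $G=\R\times\C$ of translations
and meets it in a lattice. Here $\fn=\C$, and $\fg/\fn=\R$ is abelian.

\textbf{3. The splitting need not descend.} Let $Y$ be the universal elliptic
curve with level three structure. Then $X=\mathbb{H}\times\C$, and $\Gamma$ is
a lattice in $G=\mathrm{SL}_{2}(\R)\ltimes\R^{2}$. The ideal $\fn$ consists of
the fields $(a\tau+b)\,\partial/\partial z$ with $a,b\in\R$, and
$D=\mathbb{H}$. The family is not isotrivial, so it does not become a product
on any finite covering.

\textbf{4. The lattice condition is not automatic.} Let $Y$ be a smooth Hilbert
modular surface, and let $G=\mathrm{PSL}_{2}(\R)$ act on the first factor of
$X=\mathbb{H}\times\mathbb{H}$. Then $\Gamma$ normalizes $G$, but
$\Gamma\cap G$ is trivial and $\rho(\Gamma)$ is dense. Property \textbf{B} of
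Theorem \ref{Split} fails, while the other three properties hold.

\end{document}
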